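\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\UR}{UR}
\DeclareMathOperator{\PQE}{PQE}
\DeclareMathOperator{\el}{el}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\sP}{\#\mathrm{P}}

\begin{document}

\title{Uniform reliability for homomorphism-closed queries of arbitrary arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the \emph{uniform reliability} of a Boolean query, the problem of counting the subsets of a given database that satisfy it. Our main result is that for every query closed under homomorphisms, over any finite relational signature, this problem is in $\FP$ or $\sP$-hard. It is $\sP$-hard whenever the query is not a union of conjunctive queries. The dichotomy was open already for unions of conjunctive queries, and the hardness statement was known only for binary signatures. It follows that the dichotomy of Dalvi and Suciu for probabilistic databases extends to all homomorphism-closed queries, which answers a question of Amarilli and Ceylan. The two dichotomies have different borders: we give a query that is $\sP$-hard on probabilistic databases but whose uniform reliability is in $\FP$.
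\end{abstract}

\maketitle

\section{Introduction}

\subsection{Reliability, probabilistic databases, and safety}

Every Boolean query $Q$ over a finite relational signature gives rise to a counting problem $\UR(Q)$, its \emph{uniform reliability}: given a database $I$, viewed as a finite set of facts, determine how many subsets of $I$ satisfy $Q$. Examples are counting the subgraphs of a digraph that contain a triangle, those that are not $3$-colourable, and those that contain a path between two fixed vertices~\cite{Valiant}. In these examples $Q$ is \emph{closed under homomorphisms} (in the last one, under those fixing the two vertices). The same is true of every union of conjunctive queries (UCQ), of every Datalog query, and of the complement of every constraint satisfaction problem with a fixed template.

In \emph{probabilistic query evaluation} $\PQE(Q)$, each fact of the input carries a rational probability, the facts are kept independently, and one asks for the probability that $Q$ holds~\cite{GGH,DS}. Up to a factor $2^{|I|}$, uniform reliability is the case where all probabilities are $1/2$. Dalvi and Suciu~\cite{DS} divided the UCQs into \emph{safe} ones, for which $\PQE(Q)$ is in $\FP$, and \emph{unsafe} ones, for which it is $\sP$-hard.

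Their hardness proof chooses the probabilities freely, so it does not apply to the unweighted problem. Amarilli and Kimelfeld~\cite{AK} showed that unsafe conjunctive queries without self-joins have $\sP$-hard uniform reliability. Kenig and Suciu~\cite{KS} showed that every unsafe UCQ stays hard when the probabilities are restricted to $\{0,1/2,1\}$, and they removed the value $1$ for a special class of queries. The complexity of $\UR(Q)$ for general UCQs was left open in both papers.

\subsection{Uniform reliability of homomorphism-closed queries}

Beyond UCQs, Amarilli and Ceylan~\cite{AC} proved that $\PQE(Q)$ is $\sP$-hard for every homomorphism-closed query over a \emph{binary} signature that is not a UCQ. Amarilli~\cite{Am} strengthened this to $\UR(Q)$. Both papers leave signatures of higher arity open.

We close both gaps, which to our knowledge have remained open. The tractable queries, which we call \emph{tame}, are described in Definition~\ref{def:tame}. Roughly, a UCQ is tame if, after an inclusion--exclusion step, facts without a common element are never correlated, and the same holds recursively in the neighbourhood of a fact.

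\begin{restatable}{theorem}{mainthm}\label{thm:main}
Let $Q$ be a Boolean query over a finite relational signature that is closed under the homomorphisms fixing some finite set of constants. If $Q$ is a tame UCQ, then $\UR(Q)$ is in $\FP$. Otherwise, and in particular if $Q$ is not a UCQ, $\UR(Q)$ is $\sP$-hard.
\end{restatable}

Together with~\cite{DS}, this classifies probabilistic evaluation for the same class of queries, and hence for all Datalog queries.

\begin{restatable}{corollary}{pqecor}\label{cor:pqe}
Let $Q$ be as in Theorem~\ref{thm:main}. Then $\PQE(Q)$ is in $\FP$ if $Q$ is a safe UCQ, and $\sP$-hard otherwise.
\end{restatable}

The results of~\cite{AK,KS} suggest that every unsafe UCQ has hard uniform reliability. This is false unless $\FP=\sP$, so a new criterion is needed in Theorem~\ref{thm:main}.

\begin{restatable}{proposition}{exprop}\label{prop:example}
Let $Q^\dagger$ be the query
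\begin{align*}
\exists x,y\;\big[\,&(A(x)\wedge S_1(x,y)\wedge S_2(x,y))\vee(T_1(x,y)\wedge T_2(x,y)\wedge B(y))\\
{}\vee{}&(E(x,y)\wedge S_1(x,y)\wedge T_1(x,y))\vee(E(x,y)\wedge S_2(x,y)\wedge T_2(x,y))\,\big].
\end{align*}
Then $\UR(Q^\dagger)$ is in $\FP$, while $\PQE(Q^\dagger)$ is $\sP$-hard.
\end{restatable}

Whether tameness is decidable is not settled here.

\subsection{Related work}

Our strategy comes from the work of Nagy and Pinsker~\cite{NP} on strict width, which extends results of Wrona~\cite{Wrona} beyond binary signatures. They compose an \emph{implication} between two tuples with itself many times. By finite duality, the obstructions have bounded size and cannot follow the whole chain, and this produces a \emph{critical} relation. We replace implications by correlations between two facts. The complement of a UCQ has finite duality, so after enough compositions no obstruction meets both ends of the chain, and the chain behaves like an edge of a spin system. The new difficulty is that correlations can cancel, as they do for $Q^\dagger$. We show that composing a correlation with its own mirror image avoids this. No theorem of~\cite{NP} is used.

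The decomposition in Section~\ref{sec:const} is the inclusion--exclusion step of~\cite{DS}, treated in the spirit of the connection algebras of~\cite{FLS}. Long gadgets and their transfer matrices already appear in~\cite{DS,KS}. Lemma~\ref{lem:spin} adapts the stretching and thickening method of Dyer and Greenhill~\cite{DG} to vertex weights of both signs. The dissociation of an edge is due to Amarilli and Ceylan~\cite{AC}; we dissociate two arbitrary sets of elements instead. The induction in Lemma~\ref{lem:closed} follows the proof that there are only finitely many structures of bounded tree-depth up to homomorphic equivalence~\cite{NO}.

\section{Preliminaries}

\subsection{Instances and queries}\label{sec:queries}

A \emph{signature} $\sigma$ is a finite set of relation symbols, possibly including nullary ones. Its \emph{arity} is the largest arity of a symbol. A \emph{fact} is an expression $F=R(a_1,\dots,a_n)$, and $\el(F)=\{a_1,\dots,a_n\}$ is its set of elements. A fact $F$ \emph{meets} a set $X$ if $\el(F)\cap X\neq\emptyset$, and lies \emph{inside} $X$ if $\el(F)\subseteq X$. Two facts are \emph{disjoint} if they have no common element.

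An \emph{instance} is a finite set of facts, and $I-F$ stands for $I\setminus\{F\}$. We write $I\to J$ if there is a homomorphism, that is, a map on elements sending the facts of $I$ to facts of $J$. Distances are measured in the Gaifman graph, where two elements are adjacent if they occur in a common fact. The distance between facts $F,G$ is that between $\el(F)$ and $\el(G)$. An instance is \emph{connected} if it is non-empty, has no nullary facts, and has a connected Gaifman graph.

A \emph{query} is a class $Q$ of instances such that $I\in Q$ and $I\to J$ imply $J\in Q$. A \emph{support} of $Q$ is an inclusion-minimal member of $Q$. A query is a \emph{UCQ} if there are finitely many instances, its \emph{patterns}, such that $I\in Q$ exactly when some pattern maps to $I$. Equivalently, its supports have bounded size. Put
\[
f_Q(I)=\begin{cases}1&\text{if }I\notin Q,\\0&\text{if }I\in Q,\end{cases}
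\qquad\qquad Z_Q(I)=\sum_{J\subseteq I}f_Q(J).
\]
We identify $\UR(Q)$ with the problem of computing $Z_Q$. All reductions are polynomial-time Turing reductions. Since the non-members of $Q$ are closed under subsets,
\begin{equation}\label{eq:mono}
Z_Q(I-F)\leq Z_Q(I)\leq 2Z_Q(I-F).
\end{equation}
For instances $U$ and $I$ without a common fact, inclusion--exclusion gives
\begin{equation}\label{eq:ie}
\sum_{J\subseteq I}f_Q(U\cup J)=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}Z_Q(U'\cup I).
\end{equation}
Thus a bounded number of facts can be made certain. The case $I=\emptyset$ shows that $Z_Q$ determines $f_Q$.

Let $X$ be a finite set of elements. The signature $\sigma_X$ has one symbol for each $R\in\sigma$ and each way of filling some, possibly none, of its positions with elements of $X$. The arity of this symbol is the number of unfilled positions. The $\sigma$-instances correspond, fact by fact, to the $\sigma_X$-instances whose elements avoid $X$, and we identify the two. A query $Q$ thereby becomes a query $Q_X$ over $\sigma_X$ with the same supports. This needs only closure under the homomorphisms fixing $X$. Hence constants can be absorbed into the signature, and from now on queries have none.

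Let $\sigma_X^*\subseteq\sigma_X$ consist of the symbols with at least one filled position, and let $Q_X^*$ be the restriction of $Q_X$ to $\sigma_X^*$. Its instances are those in which every fact meets $X$. Clearly $\UR(Q_X^*)$ reduces to $\UR(Q)$. If $\sigma$ has arity $k\geq1$, then $\sigma_X^*$ has arity less than $k$.

\subsection{Connected queries and constituents}\label{sec:const}

A UCQ is \emph{connected} if all its supports are connected; this includes the empty query. For a connected UCQ $Q$, we have $Z_Q\geq1$, every nullary fact doubles $Z_Q$, and both $f_Q$ and $Z_Q$ are multiplicative over disjoint unions. We use Dedekind's lemma: distinct homomorphisms from a monoid into $\mathbb R^\times$ are linearly independent.

\begin{lemma}\label{lem:const}
Let $Q$ be a UCQ. There are pairwise distinct connected UCQs $Q_1,\dots,Q_r$ and integers $c_{U,j}$ such that
\begin{equation}\label{eq:dec}
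f_Q(U\cup I)=\sum_j c_{U,j}\,f_{Q_j}(I)
\end{equation}
for all sets $U$ of nullary facts and all instances $I$ without nullary facts, and such that for each $j$ some $c_{U,j}$ is non-zero. Moreover:
\begin{enumerate}
\item each $\UR(Q_j)$ reduces to $\UR(Q)$;
\item there is an instance $P$ without nullary facts such that the numbers $Z_{Q_j}(P)$ are pairwise distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Every pattern of $Q$ is a disjoint union of nullary facts and connected instances. So for fixed $U$, the value $f_Q(U\cup I)$ is a Boolean function of finitely many indicators $[K\not\to I]$ with $K$ connected. Write this function as a multilinear polynomial with integer coefficients. Each monomial equals $f_{Q'}(I)$ for a connected UCQ $Q'$. Collecting equal queries and discarding those whose coefficients all vanish gives~\eqref{eq:dec}.

The functions $Z_{Q_j}$ are pairwise distinct homomorphisms on the monoid of isomorphism types of instances without nullary facts under disjoint union $\sqcup$. By Dedekind's lemma there are instances $P_1,\dots,P_r$ such that the matrix $(Z_{Q_j}(P_i))_{i,j}$ is invertible. By~\eqref{eq:ie} applied to $I\sqcup P_i$, an oracle for $Z_Q$ yields $\sum_jc_{U,j}Z_{Q_j}(I)Z_{Q_j}(P_i)$ for all $U$ and $i$. Solving this linear system gives all the numbers $c_{U,j}Z_{Q_j}(I)$, which proves (1).

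For (2), let $P$ be the disjoint union of $n_i$ copies of $P_i$ for $i=1,\dots,r$. Then $\log Z_{Q_j}(P)=\sum_in_i\log Z_{Q_j}(P_i)$. These linear forms are pairwise distinct, so it suffices to choose $(n_i)\in\mathbb N^r$ outside finitely many hyperplanes.
\end{proof}

By Dedekind's lemma applied to the $f_{Q_j}$, the queries $Q_j$ are determined by $Q$. We call them its \emph{constituents}.

An \emph{$X$-piece} is an instance with no fact inside $X$. Let $Q_j$ now be the constituents of $Q_X$, and abbreviate $f_j=f_{Q_j}$ and $Z_j=Z_{Q_j}$. Let $U$ be a set of facts inside $X$, and let $P_1,\dots,P_t$ be $X$-pieces that pairwise share no element outside $X$. Then~\eqref{eq:dec} gives
\begin{align}
f_Q(U\cup P_1\cup\dots\cup P_t)&=\sum_jc_{U,j}\prod_if_j(P_i),\label{eq:gluef}\\
Z_Q(U\cup P_1\cup\dots\cup P_t)&=\sum_jc_j(U)\prod_iZ_j(P_i),\qquad\text{where }c_j(U)=\sum_{U'\subseteq U}c_{U',j}.\label{eq:glueZ}
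\end{align}

\subsection{Two hardness theorems}

The proof of Theorem~\ref{thm:main} relies on the following results. The second is needed only for queries that are not UCQs.

\begin{theorem}[Bulatov and Grohe~\cite{BG}]\label{thm:BG}
Let $C$ be a symmetric $n\times n$ matrix of rank at least $2$ with positive rational entries. Given a multigraph $(V,E)$, it is $\sP$-hard to compute $\sum_{s\colon V\to[n]}\prod_{uv\in E}C_{s(u)s(v)}$.
\end{theorem}

\begin{theorem}[Amarilli~\cite{Am}]\label{thm:Am}
Let $Q$ be a homomorphism-closed query over a signature of binary relation symbols. If $Q$ is not a UCQ, then $\UR(Q)$ is $\sP$-hard.
\end{theorem}

\section{Proof of the main result}

\subsection{Local and tame queries}

We begin with the counting analogue of an implication, and with the algorithm that applies in its absence.

\begin{definition}
Let $Q$ be a connected UCQ. Two distinct facts $F,G\in I$ are \emph{correlated in $I$} if
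\[
Z_Q(I)\,Z_Q(I-F-G)\neq Z_Q(I-F)\,Z_Q(I-G).
\]
The query $Q$ is \emph{local} if no instance contains two disjoint correlated facts.
\end{definition}

A nullary fact is never correlated with another fact, and deleting it does not affect other correlations. We may therefore ignore nullary facts when discussing correlations.

\begin{definition}\label{def:tame}
Every UCQ over a signature of arity $0$ is \emph{tame}. A UCQ over a signature of arity $k\geq1$ is \emph{tame} if each of its constituents $Q'$ is local and $(Q')_X^*$ is tame, where $X$ is a set of $k$ elements.
\end{definition}

\begin{proposition}\label{prop:tame}
If $Q$ is a tame UCQ, then $\UR(Q)$ is in $\FP$.
\end{proposition}

\begin{proof}
We use induction on the arity $k$. For $k=0$ there are only finitely many instances. Let $k\geq1$. By~\eqref{eq:dec}, it suffices to compute $Z=Z_{Q'}$ for each constituent $Q'$, on instances $I=\{F_1,\dots,F_n\}$ without nullary facts.

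Let $I_i=\{F_1,\dots,F_i\}$, and let $N_i$ consist of the facts of $I_i$ that meet $\el(F_i)$. Since $Q'$ is local, deleting a fact disjoint from $F_i$ from an instance $J\ni F_i$ does not change the ratio $Z(J)/Z(J-F_i)$. Hence
\[
Z(I)=\prod_{i=1}^n\frac{Z(I_i)}{Z(I_i-F_i)}=\prod_{i=1}^n\frac{Z(N_i)}{Z(N_i-F_i)}.
\]
All facts of $N_i$ meet a $k$-element set $X\supseteq\el(F_i)$. So each numerator and denominator on the right is a value of $Z_{(Q')^*_X}$, which is computable in polynomial time by induction.
\end{proof}

\subsection{Spin systems with signed weights}

The coefficients $c_j(U)$ in~\eqref{eq:glueZ} can be negative. We therefore need the following variant of Theorem~\ref{thm:BG}.

\begin{lemma}\label{lem:spin}
Let $A$ be a symmetric matrix of rank at least $2$ with positive rational entries, indexed by a finite set $S$. For $j\in S$, let $c_j$ be non-zero rationals and let $\theta_j$ be pairwise distinct positive rationals. Given a loopless multigraph $(V,E)$ and exponents $t_v\in\mathbb N$ in unary, it is $\sP$-hard to compute
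\begin{equation}\label{eq:spin}
\sum_{s\colon V\to S}\ \prod_{v\in V}c_{s(v)}\theta_{s(v)}^{t_v}\prod_{uv\in E}A_{s(u)s(v)}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: merging proportional rows.}
Partition $S$ into classes $S_1,\dots,S_n$ according to proportionality of the rows of $A$. Then $n\geq2$. Let $B$ be the principal submatrix on a set of representatives. There are rationals $\mu_i>0$ with $A_{ij}=\mu_i\mu_jB_{\kappa\lambda}$ for $i\in S_\kappa$ and $j\in S_\lambda$, and the rows of $B$ are pairwise non-proportional.

The sum~\eqref{eq:spin} equals the corresponding sum over maps $V\to[n]$ with edge matrix $B$, in which a vertex of degree $d$, exponent $t$ and value $\kappa$ has weight
\[
D_{d,t}(\kappa)=\sum_{i\in S_\kappa}c_i\mu_i^d\theta_i^t.
\]
We view $D_{d,t}$ as a diagonal matrix. Let $\eta_\kappa=\max_{i\in S_\kappa}\theta_i$; these numbers are pairwise distinct. For fixed $d$, the quotient $D_{d,t}(\kappa)/\eta_\kappa^t$ tends to a non-zero limit as $t\to\infty$. In particular, $D_{d,t}$ is invertible for large $t$.

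\emph{Step 2: an invertible gadget.}
Let $p=n-1$. For $\mathbf k\in[n]^p$, let $v_{\mathbf k}\in\mathbb Q^n$ have the entries $v_{\mathbf k}(\kappa)=\prod_lB_{\kappa k_l}$. These vectors span $\mathbb Q^n$. Indeed, fix $\kappa$, and for each $\lambda\neq\kappa$ choose a linear form that vanishes on row $\lambda$ of $B$ but not on row $\kappa$. Evaluating the product of these $p$ forms on the rows of $B$ gives a non-zero multiple of the $\kappa$-th unit vector, and this vector is a linear combination of the $v_{\mathbf k}$.

Choose positive integers $e_1,\dots,e_p$ such that the numbers $\eta(\mathbf k)=\prod_l\eta_{k_l}^{e_l}$ are pairwise distinct. This only requires avoiding finitely many hyperplanes. Join two terminals by $p$ parallel paths of length two, and give the $l$-th middle vertex the exponent $te_l$. Summing over the values of the middle vertices, this gadget acts as an edge with matrix
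\[
M=\sum_{\mathbf k}w(\mathbf k)\,v_{\mathbf k}v_{\mathbf k}^{\mathsf T},\qquad w(\mathbf k)=\prod_lD_{2,te_l}(k_l).
\]
By the Cauchy--Binet formula,
\[
\det M=\sum_{\mathcal K}\det(v_{\mathbf k}:\mathbf k\in\mathcal K)^2\prod_{\mathbf k\in\mathcal K}w(\mathbf k),
\]
where $\mathcal K$ ranges over the index sets of bases. A matroid with pairwise distinct weights has a unique basis of maximum weight, so exactly one $\mathcal K$ maximizes $\prod_{\mathbf k\in\mathcal K}\eta(\mathbf k)$. Its term dominates as $t\to\infty$. Fix $t$ so large that $M$ is invertible. Also fix exponents for the degrees $2p$ and $2p+1$ such that the resulting weight matrices $D$ and $D'$ are invertible.

\emph{Step 3: removing the vertex weights.}
Let $H$ be a multigraph without isolated vertices, and double each of its edges. Replace each vertex, now of some degree $d\geq2$, by a cycle of $d$ \emph{special} edges, and attach one of its $d$ edge ends to each vertex of the cycle. Let $N$ be the number of special edges.

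For $h\geq0$, replace every special edge by $h+1$ copies of the gadget in series. The inner terminals have degree $2p$ and the cycle vertices have degree $2p+1$; give them the exponents fixed above. The result is a loopless input for~\eqref{eq:spin}, in which the cycle vertices have weights $D'$ and each special edge acts by the matrix $(MD)^hM$. Let $y(h)$ be its value. Since $MD$ is invertible, the same expression defines $y(h)$ for all $h\in\mathbb Z$.

The number $y(h)$ is a homogeneous polynomial of degree $N$ in the entries of $(MD)^h$, with coefficients independent of $h$. There are $L=\binom{N+n^2-1}{n^2-1}$ monomials of degree $N$ in these entries. Passing from $h$ to $h+1$ transforms the vector of these monomials by an invertible $L\times L$ matrix, which can be computed in polynomial time. By the Cayley--Hamilton theorem, its characteristic polynomial gives a linear recurrence for $y$ with non-zero constant coefficient. Hence $y(-1)$ can be computed from $y(0),\dots,y(L-1)$.

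For $h=-1$, the special edges act by the diagonal matrix $D^{-1}$. So all vertices of a cycle of length $d$ take the same value $\kappa$, and together they contribute $\Delta_\kappa^d$, where $\Delta=D'D^{-1}$. Therefore $y(-1)$ is the sum in Theorem~\ref{thm:BG} for $H$ and the matrix
\[
C_{\kappa\lambda}=(\Delta_\kappa B_{\kappa\lambda}\Delta_\lambda)^2.
\]
This matrix is symmetric and positive. Its rows are pairwise non-proportional because those of the positive matrix $B$ are. Isolated vertices only contribute factors $n$, so Theorem~\ref{thm:BG} applies.
\end{proof}

\subsection{Critical instances}

In this subsection and the next, $Q$ is a connected UCQ whose supports have at most $m\geq1$ facts, and $Z=Z_Q$. Any two elements of a support are at distance at most $m$ in it. This is the form in which we use finite duality.

\begin{definition}
An instance $I$ without nullary facts is \emph{critical} if it has an automorphism $\tau$ with $\tau^2=\mathrm{id}$ that exchanges two facts $G_1,G_2$ which are correlated in $I$ and at distance greater than $m+2$.
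\end{definition}

\begin{lemma}\label{lem:critical}
If there is a critical instance, then $\UR(Q)$ is $\sP$-hard.
\end{lemma}

\begin{proof}
For $i=1,2$, let $X_i$ be the set of elements at distance exactly $1$ from $\el(G_i)$. The distance between $X_1$ and $X_2$ is greater than $m$. Partition $I$ into
\begin{itemize}
\item the sets $P_i$ of facts that meet $\el(G_i)$;
\item the sets $U_i$ of facts inside $X_i$;
\item the set $W$ of remaining facts.
\end{itemize}
All elements of $P_i$ lie in $\el(G_i)\cup X_i$. The map $\tau$ exchanges the indices $1$ and $2$ and preserves $W$. Write $X=X_1$ and $U=U_1$, and use the notation of~\eqref{eq:gluef} and~\eqref{eq:glueZ} for the constituents of $Q_X$.

Let $H=(V,E)$ be a loopless multigraph with an $X$-piece $P_v$ for every vertex $v$. Build an instance $I_H$ as follows. For each $v$, take a copy $X_v$ of $X$, called a \emph{site}, and attach to it copies of $U$ and of $P_v$. For each edge $uv$, take a copy of $W$. For every $x\in X$, identify the element $x$ of this copy with the copy of $x$ in $X_u$, and the element $\tau(x)$ with the copy of $x$ in $X_v$. All other elements are kept distinct.

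For $K\subseteq W$, let $K^\circ$ be the set of facts of $K$ that do not meet $X_2$. This is an $X$-piece. Put
\[
A_{ij}=\sum_{K\subseteq W}f_i(K^\circ)\,f_j((\tau K)^\circ).
\]
The substitution $K\mapsto\tau K$ shows that $A$ is symmetric, and the term $K=\emptyset$ shows that its entries are positive. We claim that
\begin{equation}\label{eq:IH}
Z(I_H)=\sum_s\ \prod_{v\in V}c_{s(v)}(U)\,Z_{s(v)}(P_v)\prod_{uv\in E}A_{s(u)s(v)},
\end{equation}
where $s$ ranges over the maps from $V$ to the indices of the constituents.

A path between distinct sites crosses a copy of $W$ from one end to the other, so it has length greater than $m$. Hence every support contained in $I_H$ meets at most one site. For $J\subseteq I_H$, let $J_v$ consist of the facts of $J$ that belong to a copy of $U$, $P_v$ or $W$ attached to $X_v$ and that meet no other site. Since supports are connected, a support in $J$ that meets $X_v$ is contained in $J_v$. A support that meets no site lies within a single attached copy, and so it is also contained in some $J_v$. Thus
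\[
f_Q(J)=\prod_{v\in V}f_Q(J_v).
\]
Now $J_v$ is the union of a set of facts inside $X_v$, a subset of the copy of $P_v$, and one $X_v$-piece for each edge at $v$. These pieces share no element outside $X_v$. Expand each factor $f_Q(J_v)$ by~\eqref{eq:gluef}, and sum independently over the parts of $J$ in the various copies. This gives~\eqref{eq:IH}.

Let $S=\{j\mid c_j(U)\neq0\}$. Only maps $s\colon V\to S$ contribute to~\eqref{eq:IH}. Suppose that the restriction of $A$ to $S\times S$ had rank at most $1$. Then for a single edge $uv$, the right-hand side of~\eqref{eq:IH} would be a function of $P_u$ times a function of $P_v$. The four choices $P_u,P_v\in\{P_1,P_1-G_1\}$ yield copies of $I$, $I-G_1$, $I-G_2$ and $I-G_1-G_2$. So $G_1$ and $G_2$ would not be correlated. Hence the rank is at least $2$.

By Lemma~\ref{lem:const}(2) for $Q_X$, there is an $X$-piece $P$ such that the numbers $\theta_j=Z_j(P)$ are pairwise distinct. If $P_v$ consists of $t_v$ copies of $P$ sharing only elements of $X$, then~\eqref{eq:IH} becomes~\eqref{eq:spin}. The instance $I_H$ has polynomial size, so Lemma~\ref{lem:spin} completes the proof.
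\end{proof}

\subsection{Composition of correlations}

We now obtain a critical instance from any pair of disjoint correlated facts. The first lemma is what excludes cancellation.

\begin{lemma}\label{lem:exp}
Let $z(r,s)=\sum_jc_ja_j^rb_j^s$ be a finite sum with real $c_j$ and with $a_j,b_j>0$. Suppose that
\begin{equation}\label{eq:square}
z(r+2,s)\,z(r,s+2)=z(r+1,s+1)^2\qquad\text{for all }r,s\in\mathbb N.
\end{equation}
Then there is $\rho>0$ such that $z(0,s)=\rho^sz(s,0)$ for all $s\in\mathbb N$.
\end{lemma}

\begin{proof}
Merge terms with the same pair $(a_j,b_j)$, and discard those with coefficient zero. Number the remaining terms so that the pairs $(a_j,b_j)$ decrease lexicographically. It suffices to show that all ratios $\rho_j=b_j/a_j$ are equal. The difference of the two sides of~\eqref{eq:square} is
\[
\sum_{i<j}c_ic_j(a_ib_j-a_jb_i)^2(a_ia_j)^r(b_ib_j)^s,
\]
and the term for $i<j$ is non-zero exactly if $\rho_i\neq\rho_j$.

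Suppose that the ratios are not all equal, and let $l$ be least with $\rho_l\neq\rho_1$. Every non-zero term has $j\geq l$. The lexicographic order is compatible with coordinatewise multiplication. Hence $(a_1a_l,b_1b_l)$ is strictly larger than $(a_ia_j,b_ib_j)$ for every other non-zero term. By Dedekind's lemma for the monoid $\mathbb N^2$, the sum does not vanish identically. This contradicts~\eqref{eq:square}.
\end{proof}

\begin{lemma}\label{lem:mirror}
Let $I$ be an instance without nullary facts, and let $F,G$ be correlated in $I$ and at distance $d\geq1$. Then there is an instance $I'$ without nullary facts and an involutive automorphism of $I'$ exchanging two facts that are correlated in $I'$ and at distance at least $2d$.
\end{lemma}

\begin{proof}
Let $X=\el(F)$, let $U$ be the set of facts of $I$ inside $X$, and let $P=I\setminus U$. Then $F\in U$ and $G\in P$. For $U'\in\{U,U-F\}$, let $I_{U'}(r,s)$ be the union of $U'$, of $r$ copies of $P-G$, and of $s$ copies of $P$, where the copies share only elements of $X$. By~\eqref{eq:glueZ},
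\[
z_{U'}(r,s):=Z(I_{U'}(r,s))=\sum_jc_j(U')\,Z_j(P-G)^r\,Z_j(P)^s.
\]

Suppose that both $z_U$ and $z_{U-F}$ satisfy~\eqref{eq:square}, and let $\rho$ and $\rho'$ be the numbers that Lemma~\ref{lem:exp} provides for them. For all $s$ we have
\[
\frac{z_U(0,s)}{z_{U-F}(0,s)}=\Big(\frac{\rho}{\rho'}\Big)^s\,\frac{z_U(s,0)}{z_{U-F}(s,0)}.
\]
By~\eqref{eq:mono}, both quotients of values of $z$ lie in $[1,2]$. Letting $s$ grow gives $\rho=\rho'$. On the other hand, the case $s=1$ of Lemma~\ref{lem:exp} gives
\[
\rho=\frac{Z(I)}{Z(I-G)}\qquad\text{and}\qquad\rho'=\frac{Z(I-F)}{Z(I-F-G)}.
\]
These numbers differ because $F$ and $G$ are correlated, a contradiction.

So~\eqref{eq:square} fails for some $U'$, $r$ and $s$. Let $I'=I_{U'}(r,s+2)$, and let $G_1,G_2$ be the copies of $G$ in two different copies of $P$. Deleting one or both of them gives a copy of $I_{U'}(r+1,s+1)$ or of $I_{U'}(r+2,s)$, respectively. Hence they are correlated in $I'$. Swapping the two copies of $P$ is an involutive automorphism.

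Finally, every path from $G_1$ to $G_2$ visits $X$. Folding all copies back onto $P$ is a homomorphism $I'\to I$ fixing $X$, so each $G_i$ is at distance at least $d$ from $X$. The distance between $G_1$ and $G_2$ is therefore at least $2d$.
\end{proof}

\begin{proposition}\label{prop:nonlocal}
If a connected UCQ $Q$ is not local, then $\UR(Q)$ is $\sP$-hard.
\end{proposition}

\begin{proof}
Start with two disjoint correlated facts, and apply Lemma~\ref{lem:mirror} at least once and until the distance exceeds $m+2$. The resulting instance is critical, so Lemma~\ref{lem:critical} applies.
\end{proof}

\subsection{Dissociations}

It remains to treat queries that are not UCQs.

\begin{definition}
Let $I$ be an instance, and let $X,Y$ be disjoint sets of its elements. A fact is \emph{mixed} if it meets both $X$ and $Y$. Take fresh copies $X'$ and $Y'$ of $X$ and $Y$. The \emph{dissociation} $I^{X,Y}$ arises from $I$ by replacing each mixed fact by two facts: in one, the elements of $X$ are replaced by their copies, and in the other, the elements of $Y$ are. A query $Q$ is \emph{closed under dissociation} if $I\in Q$ always implies $I^{X,Y}\in Q$.
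\end{definition}

Note that $I^{X,Y}\to I$.

\begin{lemma}\label{lem:notclosed}
If a query $Q$ is not closed under dissociation, then $\UR(Q)$ is $\sP$-hard.
\end{lemma}

\begin{proof}
Let $I\in Q$ and $I^{X,Y}\notin Q$. Let $I_0$ consist of the facts of $I$ that meet neither $X$ nor $Y$. Let $\sigma'$ have a binary symbol $R_F$ for every $F\in I\setminus I_0$. Call a fact $R_F(a,b)$ \emph{active} if $F$ is mixed or $a=b$.

Given a $\sigma'$-instance $K$, take fresh copies $X_a$ and $Y_a$ of $X$ and $Y$ for each element $a$ of $K$. For each active fact $R_F(a,b)\in K$, form the fact obtained from $F$ by replacing $X$ with $X_a$ and $Y$ with $Y_b$. Let $\Gamma(K)$ be the set of these facts. Distinct active facts produce distinct facts, none of which is in $I_0$. Put
\[
Q'=\{K\mid I_0\cup\Gamma(K)\in Q\}.
\]
A homomorphism $K\to K'$ induces a homomorphism $I_0\cup\Gamma(K)\to I_0\cup\Gamma(K')$, so $Q'$ is a query. If $K$ has $e$ inactive facts, then
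\[
Z_{Q'}(K)=2^e\sum_{J\subseteq\Gamma(K)}f_Q(I_0\cup J).
\]
Since $I_0$ is fixed, \eqref{eq:ie} reduces $\UR(Q')$ to $\UR(Q)$. If $Q'$ is not a UCQ, we are done by Theorem~\ref{thm:Am}.

Suppose that $Q'$ is a UCQ. Take distinct elements $a,b$. Let $K_1$ contain $R_F(a,b)$ for mixed $F$, the loop $R_F(a,a)$ for $F$ meeting $X$ but not $Y$, and the loop $R_F(b,b)$ for $F$ meeting $Y$ but not $X$. Let $K_2=K_1^{\{a\},\{b\}}$. Then $I_0\cup\Gamma(K_1)\cong I$ and $I_0\cup\Gamma(K_2)\cong I^{X,Y}$, so $K_1\in Q'$ and $K_2\notin Q'$.

By~\eqref{eq:dec}, some constituent $Q''$ of $Q'$ distinguishes $K_1$ from $K_2$. As $K_2\to K_1$, we have $K_1\in Q''$ and $K_2\notin Q''$. Let $K\subseteq K_1$ be a support of $Q''$. If $K$ had no loop at $a$, or no loop at $b$, it would map to $K_2$. So $K$ contains a loop at $a$ and a loop at $b$, and these are disjoint facts.

Let $n=|K|$. Since no proper subset of $K$ is in $Q''$, the two products in the definition of correlation are $(2^n-1)2^{n-2}$ and $2^{n-1}2^{n-1}$. They differ, so $Q''$ is not local. Proposition~\ref{prop:nonlocal} and Lemma~\ref{lem:const}(1) finish the proof.
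\end{proof}

\begin{lemma}\label{lem:closed}
Every query that is closed under dissociation is a UCQ.
\end{lemma}

\begin{proof}
We prove the following by induction on the arity $k$ of the signature $\sigma$. There is a number $b(\sigma)$ such that for every query $Q$ over $\sigma$ closed under dissociation and every $I\in Q$, some $I^*\in Q$ with at most $b(\sigma)$ facts maps to $I$. This suffices: if $I$ is a support, then it equals the image of $I^*$, so the supports have bounded size. For $k=0$, take $b(\sigma)=|\sigma|$.

Let $k\geq1$. Let $U$ be the set of nullary facts of $I$, and let $F_1,\dots,F_n$ be the other facts. Put $J_i=\{F_i,\dots,F_n\}$, and let $N_i$ be a copy, on fresh elements, of the set of facts of $J_i$ that meet $\el(F_i)$. We claim that
\[
U\cup N_1\cup\dots\cup N_{i-1}\cup J_i\in Q\qquad\text{for }i=1,\dots,n+1.
\]
For $i=1$ this instance is $I$. To pass from $i$ to $i+1$, dissociate with $X=\el(F_i)$ and with $Y$ the set of the other elements of $J_i$. This turns $J_i$ into a disjoint union of two instances. The one on $X\cup Y'$ is isomorphic to $N_i$. The one on $X'\cup Y$ is isomorphic to the set of facts of $J_i$ that are not inside $X$, which is a subset of $J_{i+1}$. The claim follows by closure under homomorphisms.

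Thus $U\cup N_1\cup\dots\cup N_n$ belongs to $Q$ and maps to $I$. We now shrink the $N_i$ one at a time. Let $R$ be the current instance without $N_i$. Choose a $k$-element set $X$, disjoint from the elements of $R$, that is met by every fact of $N_i$. Consider the class of $\sigma_X^*$-instances $P$ with $R\cup P\in Q$, where the elements of $P$ are taken disjoint from those of $R$. This class is a query that contains $N_i$ and is closed under dissociation. By induction, we can replace $N_i$ by an instance with at most $b(\sigma_X^*)$ facts that maps to $N_i$.

In the end we have a member of $Q$ that maps to $I$ and is the disjoint union of $U$ and of instances of bounded size. Keep only one of these instances from each isomorphism type. The result is a homomorphic image of this member, so it is still in $Q$. It still maps to $I$, and its size is bounded in terms of $\sigma$.
\end{proof}

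\subsection{Proof of Theorem~\ref{thm:main}}

\mainthm*

\begin{proof}
We absorb the constants into the signature as in Section~\ref{sec:queries}; tameness refers to the resulting query. If $Q$ is not a UCQ, then it is not closed under dissociation by Lemma~\ref{lem:closed}, and $\UR(Q)$ is $\sP$-hard by Lemma~\ref{lem:notclosed}. If $Q$ is a tame UCQ, then Proposition~\ref{prop:tame} applies.

For a UCQ $Q$ that is not tame, we use induction on the arity, which is at least $1$. By definition, $Q$ has a constituent $Q'$ such that $Q'$ is not local or $(Q')_X^*$ is not tame. In the first case, $\UR(Q')$ is $\sP$-hard by Proposition~\ref{prop:nonlocal}. In the second case, $\UR((Q')_X^*)$ is $\sP$-hard by induction, and it reduces to $\UR(Q')$. In both cases, Lemma~\ref{lem:const}(1) transfers the hardness to $\UR(Q)$.
\end{proof}

\pqecor*

\begin{proof}
For UCQs this is the theorem of Dalvi and Suciu~\cite{DS}. For all other queries it follows from Theorem~\ref{thm:main}, since $\UR(Q)$ reduces to $\PQE(Q)$.
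\end{proof}

\exprop*

\begin{proof}
Let $I$ be an instance, let $(a,b)$ be an ordered pair of its elements, and let $i,j\in\{0,1\}$. Consider the binary facts of $I$ on $(a,b)$. Let $w_{ab}(i,j)$ be the number of sets of these facts that satisfy no disjunct at $(x,y)=(a,b)$, when $A(a)$ is present exactly if $i=1$ and $B(b)$ is present exactly if $j=1$. Then
\[
Z_{Q^\dagger}(I)=\sum_{\alpha,\beta}\ \prod_{(a,b)}w_{ab}(\alpha(a),\beta(b)),
\]
where $\alpha$ and $\beta$ range over the indicator functions of the subsets of the relations $A$ and $B$ in $I$.

Every matrix $w_{ab}$ has rank $1$. If one of $S_1(a,b),S_2(a,b)$ is missing from $I$, then $w_{ab}$ does not depend on $i$. If one of $T_1(a,b),T_2(a,b)$ is missing, it does not depend on $j$. If $E(a,b)$ is missing, then the conditions on the $S$-facts and on the $T$-facts are independent.

Suppose that all five facts are in $I$. The last two disjuncts are avoided by $16$ sets without $E(a,b)$ and by $9$ sets with it. Of these $25$ sets, five contain both $S$-facts, five contain both $T$-facts, and one contains all four. Hence
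\[
w_{ab}=\begin{pmatrix}25&20\\20&16\end{pmatrix},
\]
which also has rank $1$. Write each $w_{ab}(i,j)$ as a function of $i$ times a function of $j$. The sum above then factors into sums over the individual values $\alpha(a)$ and $\beta(b)$, and can be evaluated in polynomial time.

For hardness, let $Q^-$ be the connected UCQ obtained from $Q^\dagger$ by deleting the two $E$-atoms. Giving probability $1$ to all $E$-facts on the elements of the input, and $1/2$ to the input facts, reduces $\UR(Q^-)$ to $\PQE(Q^\dagger)$. Consider the instance consisting of $A(a)$, $B(b)$ and the four $S$- and $T$-facts on $(a,b)$, where $a\neq b$. For $Q^-$, the matrix $w_{ab}$ is $\left(\begin{smallmatrix}9&8\\8&7\end{smallmatrix}\right)$. So $Z_{Q^-}$ is $32$ on this instance, $17$ after deleting either unary fact, and $9$ after deleting both. Since $32\cdot9\neq17^2$, the disjoint facts $A(a)$ and $B(b)$ are correlated. By Proposition~\ref{prop:nonlocal}, $\UR(Q^-)$ is $\sP$-hard.
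\end{proof}

\end{document}
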